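\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bs}{\backslash}
\newcommand{\ab}{|\cdot|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Non-vanishing of Rankin-Selberg Convolutions]
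{Non-vanishing of Central Values of Rankin-Selberg Convolutions: Twists of Less than Half the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rankin-Selberg convolution, non-vanishing, exterior square $L$-function, Eisenstein series}
\subjclass[2020]{Primary 11F67, 11F70; secondary 11F66}

\begin{abstract}
Let $\pi$ be a unitary cuspidal representation of $\GL_n$ over a number field, where $n\geq5$ is not divisible by $4$, and let $m=2\lfloor n/4\rfloor$, so that $m<n/2$. We prove that the complete $L$-function $L(s,\pi\times\sigma)$ is non-zero at $s=\frac12$ for infinitely many cuspidal representations $\sigma$ of $\GL_m$. Their central character is of finite order, and trivial if $n\neq6$. We do not assume that $\pi$ is self-dual, unramified or tempered.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

A basic question about a cuspidal representation $\pi$ of $\GL_n$ is whether some twist of its $L$-function is non-zero at the center of the critical strip. Given $m<n$, one asks for a cuspidal representation $\sigma$ of $\GL_m$, with central character of finite order, such that $L(\frac12,\pi\times\sigma)\neq0$. For $m=1$, Rohrlich \cite{Roh} settled the case $n=2$. Over $\Q$, the case $n=3$ is due to Luo \cite{Luo}, and the case $n=4$ to Radziwi\l\l\ and Yang \cite{RY}.

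Taking Maass forms as the twisting family, Li \cite{Li} treated $(n,m)=(3,2)$ in level one. Blomer, Li and Miller \cite{BLM} then treated $(4,2)$ for self-dual $\pi$ of level one.

In higher rank, Jana and Nunes \cite{JN} solved the case $m=n-1$ over totally real fields, for $\pi$ on $\PGL_n$ unramified and tempered at all finite places. They in fact prove non-vanishing for certain isobaric sums of degree $2m$. Yang \cite{Yang} obtained unconditional results for $m=n-1$ over any number field. All these results have $n\leq 2m$ when $m\geq2$. Beyond this point the conductor of $\pi\times\sigma$ exceeds the square of the size of the family, even if $\sigma$ runs over all forms on $\PGL_m$ of level up to a given bound.

The aim of this paper is to go past $n=2m$ for every even $m$. Below, $L(s,\pi\times\sigma)$ denotes the complete $L$-function.

\begin{theorem}\label{main}
Let $n\geq5$ be an integer not divisible by $4$, and put $m=2\lfloor n/4\rfloor$. Let $\pi$ be a unitary cuspidal representation of $\GL_n$ over a number field $F$. Then
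$$L\left(\tfrac12,\pi\times\sigma\right)\neq0$$
for infinitely many cuspidal representations $\sigma$ of $\GL_m$ over $F$ whose central character is trivial if $n\neq6$, and of finite order if $n=6$.
\end{theorem}

For instance, every cusp form on $\GL_9$, $\GL_{10}$ or $\GL_{11}$ has non-vanishing twists by $\PGL_4$. If $\pi$ is tempered at the infinite places, the gamma factors are finite at $\frac12$, and the theorem also holds for the finite part of the $L$-function. We deduce it from the following more precise statement.

\begin{theorem}\label{main2}
Let $m\geq2$ be even, let $2m<n\leq 2m+3$, and let $s_0\in\C$. Let $\pi$ be a unitary cuspidal representation of $\GL_n$ over $F$ with central character $\omega$, and let $\chi$ be a unitary Hecke character. If $n=2m+2$, assume that $\omega\chi^{m+1}$ is not of the form $\ab^{it}$. Let $v_0\nmid2$ be a finite place at which $\pi$ and $\chi$ are unramified. Then there is a cuspidal representation $\sigma$ of $\GL_m$ over $F$, with central character $\chi^{m/2}$ and supercuspidal at $v_0$, such that $L(s_0,\pi\times\sigma)\neq0$.
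\end{theorem}

Both theorems are proved in Section~\ref{sec:proof}. We integrate a cusp form in $\pi$ against degenerate Eisenstein series to obtain a meromorphic function $I(s_1,s_2,w)$. On the plane $w=\frac m2(s_2-2s_0)$, it plays the role of a generating series for twisted first moments of $L(s_0,\pi\times\sigma)$ over all levels. In particular, it vanishes on this plane if all these $L$-values do. We show this in Sections~\ref{sec:RS} and \ref{sec:unfold}. The main term of the moments appears as a pole: in Section~\ref{sec:residue} we find that
$$\Res_{w=0}I(s_1,s_2,w)=L^S(s_2,\pi,\wedge^2\otimes\chi)\,M(s_1,s_2)$$
with a harmless factor $M$. The two planes meet along $s_2=2s_0$. The problem is thus moved from the center of the critical strip to its edge, where a theorem of Shahidi \cite{Sha} applies.

For $n\leq2m+2$, our integral is that of Bump and Friedberg \cite{BF} with a larger Eisenstein series. For $n=2m+3$ it contains two Eisenstein series on $\GL_n$, and its residue has the shape of an Eulerian integral proposed by Ginzburg and recently computed by Ma \cite{Ma}. Our integrals are not Eulerian, and this causes two difficulties. The unfolding produces degenerate terms that cuspidality does not remove, and the moments include the continuous spectrum of $\GL_m$. We dispose of both with one vector at the place $v_0$, constructed in Section~\ref{sec:vector} in the manner of the localized vectors of \cite{HNS,NV}. (An auxiliary supercuspidal place also removes the continuous spectrum in \cite{JN}.) This vector is attached to a polynomial of degree $m$, which we take irreducible to force cuspidality and even to keep the residue non-zero. This is why $m$ is even.

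The method gives no bound for the conductor of $\sigma$, and does not show that $\sigma$ can be taken self-dual. It would also be interesting to reach $n=2m+4$. The bound $2m+3$ is known in physics as a bound on the number of flavors in five-dimensional $\mathrm{SU}(m)$ gauge theory \cite{Yon}. That analogy was a guide to the range of $n$, but has no part in the proofs.

\section{Notations and Preliminaries}

\subsection{Groups and Characters}
Let $\A$ be the ad\`ele ring of $F$, and write $[X]=X(F)\bs X(\A)$ for an algebraic group $X$. All Haar measures are left invariant. We keep the notation of Theorem~\ref{main2} and put
$$n=2m+1+\tau,\qquad \tau\in\{0,1,2\},\qquad \iota=\lfloor\tau/2\rfloor.$$
Let $\oo$ and $\p$ be the ring of integers and the maximal ideal at $v_0$. We fix a character $\psi$ of $F\bs\A$ whose component at $v_0$ is trivial on $\p^2$ but not on $\p$.

The group $G=\GL_n$ acts on row vectors, with standard basis $e_1,\dots,e_n$. We denote by $E_{ij}$ the matrix units, by $Z$ the center, by $N$ the upper unipotent subgroup, by $P$ the subgroup fixing $e_n$, and by $K$ the standard maximal compact subgroup. Let
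$$H=\{g\in G: g_{ij}=0\text{ unless }i\equiv j\bmod 2\}.$$
For a set of indices $J$, we write $g_J$ for the corresponding principal submatrix of $g$, and $\GL(J)\subset G$ for the general linear group on these coordinates.

\subsection{Cusp Forms and Whittaker Functions}\label{sec:cusp}
We work with smooth vectors $\varphi\in\pi$. Let $p\in G(\A)$ satisfy $p_{ij}=0$ for $i\notin J$ and $j\in J$. Reduction theory and rapid decay (see \cite[I.2]{MW}) give
\begin{equation}\label{eqn:decay}
\varphi(pk)\ll_A\left(|\det p_J|\,|\det p|^{-|J|/n}\right)^{-A}\qquad(k\in K,\ A\geq0).
\end{equation}
Suppose that a Fourier coefficient $\varphi_*$ satisfies $\varphi_*(p(1+xE_{ij})k)=\psi(xy)\varphi_*(pk)$ for all $x\in\A$. By smoothness, a bound for $\varphi_*(pk)$ deduced from (\ref{eqn:decay}) may then be multiplied by a \emph{gauge} $\Phi(y)$. By this we mean a bounded function on $\A$, compactly supported in the finite ad\`eles, which decays at the infinite places faster than any prescribed power. Thus $\int_{\A^\times}\Phi(y)|y|^c\,d^\times y$ is finite for any given $c>1$.

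We need two facts about the Whittaker model of the unitary generic representation $\pi_v$. First, its restriction to $P(F_v)$ contains every smooth $(N,\psi)$-equivariant function of compact support modulo $N(F_v)$; see \cite{GK,Jac,Kem}. Second, the exponents of $\pi_v$ lie in $(-\frac12,\frac12)$ and add up to zero. Hence there is $\vartheta<\frac12$ such that, for diagonal $t$,
\begin{equation}\label{eqn:whittaker}
W(tk)\ll\delta_N(t)^{1/2}\prod_{i=1}^{n-1}|t_i/t_{i+1}|^{-\vartheta\min(i,n-i)}\Phi_v(t_i/t_{i+1}),
\end{equation}
where $\delta_N$ is the modulus character (see \cite[Section 4]{JS} and \cite[15.2]{Wal}).

\subsection{Eisenstein Series and the Exterior Square}
We use Eisenstein series induced from quasi-characters of parabolic subgroups. The sections are smooth and \emph{standard}, meaning that their restrictions to the maximal compact subgroup do not depend on the parameters. These series continue meromorphically, with singularities on a locally finite family of root hyperplanes, and have moderate growth locally uniformly in the parameters \cite{MW,Lap,BL}.

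The arithmetic input is the following theorem of Shahidi \cite{Sha}.

\begin{proposition}\label{shahidi}
Let $S$ be a finite set of places containing the infinite places and those where $\pi$ or $\chi$ ramifies. The meromorphic function $L^S(s,\pi,\wedge^2\otimes\chi)$ has no zero with $\Re(s)\geq1$.
\end{proposition}

\section{The Global Integral}\label{sec:integral}
We first define groups $Q\subset R\subset G'$. If $\tau\leq1$, we set
$$G'=H,\qquad R=H\cap P,\qquad Q=\{q\in R: q_{2m,i}=0\text{ for }i<2m\}.$$
If $\tau=2$, we set $G'=G$ and consider the spaces
$$V_0=\langle e_{2m},e_{2m+2}\rangle,\quad V_1=\langle e_i: i\text{ even or }i=n\rangle,\quad V_2=\langle e_i:i\text{ odd}\rangle.$$
Then $R$ is the stabilizer in $P$ of $V_1$ and $V_2$, and $Q$ is the stabilizer in $R$ of $V_0$. In all cases $Q$ has Levi subgroup $\GL(\cK)\times\GL(\cV)\times\GL(\cO)$, where $\cK=\{2,4,\dots,2m-2\}$, $\cO$ is the set of odd indices less than $n$, and $\cV$ is $\{2m\}$ if $\tau\leq1$ and $\{2m,2m+2\}$ if $\tau=2$.

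For $(s_1,s_2,w)\in\C^3$, put
$$\beta=\ab^{s_1},\qquad\alpha=\chi\ab^{s_2-s_1+1+\iota},\qquad\gamma=\alpha\ab^{-m-\iota-w},$$
and $\Xi(q)=\alpha(\det q_\cK)\gamma(\det q_\cV)\beta(\det q_\cO)$. We consider functions $f$ on $G'(\A)$ such that
\begin{equation}\label{eqn:section}
f(zqg)=\omega^{-1}(z)\,\Xi(q)f(g)\qquad(z\in Z(\A),\ q\in Q(\A)).
\end{equation}
If $\tau\leq1$, then $ZQ$ is a parabolic subgroup of $H$. We take $f$ to be a standard section, and let $E(g)$ be its Eisenstein series.

If $\tau=2$, we put
$$\nu=\ab^{m+1+w},\qquad\eta=\omega(\alpha\beta)^{m+2}\nu^{-2},\qquad\mu=\alpha\eta^{-1},\qquad\rho=\beta\eta^{-1}.$$
Let $f_1$ and $f_2$ be standard sections, for the stabilizers in $G$ of the flag $V_0\subset V_1$ and of the space $V_2$ respectively, with
\begin{align*}
f_1(pg)&=\eta(\det p)\,\mu(\det p|_{V_1})\,\nu^{-1}(\det p|_{V_0})f_1(g),\\
f_2(pg)&=\rho(\det p|_{V_2})f_2(g).
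\end{align*}
Then $f=f_1f_2$ satisfies (\ref{eqn:section}), and we let $E(g)$ be the product of the two Eisenstein series.

In all cases we define the meromorphic function
$$I(s_1,s_2,w)=\int_{Z(\A)G'(F)\bs G'(\A)}\varphi(g)E(g)\,dg.$$
The root hyperplanes are level sets of the following linear forms:
\begin{equation}\label{eqn:forms}
\begin{array}{ll}
\tau=0:& w,\quad ms_2+s_1-w;\\
\tau=1:& w,\quad (m+1)s_2-jw\quad(j=1,2);\\
\tau=2:& w,\quad (m+1)s_2+s_1-jw\quad(j=1,2),\quad (m+2)s_2-s_1-2w.
\end{array}
\end{equation}
The Eisenstein series converge absolutely when these forms have large real part. We call $(s_1,s_2)$ \emph{large} if $\Re(s_1)$ and $\Re(s_2-s_1)$ are both sufficiently large. Then $E$ converges absolutely at those points of the plane
$$\Pi:\quad w=\frac m2(s_2-2s_0)$$
where $(s_1,s_2)$ is large. This plane meets $w=0$ in the line $\ell=\{(s_1,2s_0,0):s_1\in\C\}$.

\begin{lemma}\label{poles}
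If $\Re(s_0)\geq\frac12$, no singular hyperplane of $I$ other than $w=0$ contains $\ell$.
\end{lemma}

\begin{proof}
For $\tau\neq1$, every form in (\ref{eqn:forms}) other than $w$ involves $s_1$. For $\tau=1$, the series $E$ is a character times an Eisenstein series of type $(m-1,1,1)$ on $\GL_{m+1}$. Its singularities are those of its constant term along the Borel subgroup \cite[I.4.10]{MW}. This constant term is a sum of products of rank one intertwining operators, attached to the roots $(i,m)$ and $(i,m+1)$. The singularities of the former depend on $w$ alone. The latter correspond to the characters $\omega\chi^{m+1}\ab^{c_i}$, where
$$c_m=(m+1)s_2-m-2w,\qquad c_i=c_m+i+w\quad(i<m).$$
On $\ell$ we have $\Re(c_i)\geq1$. As $\omega\chi^{m+1}$ is not a power of $\ab$, these operators are holomorphic there.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}
Let $\cF$ be the set of cuspidal representations of $\GL_m(\A)$ that have central character $\chi^{m/2}$ and are supercuspidal at $v_0$. We wish to rule out that
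\begin{equation}\label{eqn:hypothesis}
L(s_0,\pi\times\sigma)=0\quad\text{for all }\sigma\in\cF.
\end{equation}
Let $S$ consist of $v_0$, the infinite places, and the places where $\pi$, $\chi$ or $\psi$ ramifies. Sections~\ref{sec:vector} to \ref{sec:residue} are devoted to the next proposition.

\begin{proposition}\label{main-proposition}
Let $\Re(s_0)\geq\frac12$. One can choose $\varphi$ and $f$ so that the following hold.
\begin{enumerate}
\item[(i)] Under the assumption (\ref{eqn:hypothesis}), $I$ vanishes at every point of $\Pi$ where $(s_1,s_2)$ is large.
\item[(ii)] The pole of $I$ along $w=0$ is at most simple, and
$$\Res_{w=0}I(s_1,s_2,w)=L^S(s_2,\pi,\wedge^2\otimes\chi)\,M(s_1,s_2),$$
where $M$ is holomorphic and non-zero near some point $(s_1^0,2s_0)$.
\end{enumerate}
\end{proposition}

Let us deduce Theorem~\ref{main2}. By the functional equation, we may replace $(\pi,\chi,s_0)$ with $(\tilde\pi,\chi^{-1},1-s_0)$, so we assume $\Re(s_0)\geq\frac12$. Suppose that (\ref{eqn:hypothesis}) holds. The plane $\Pi$ is not singular, by Lemma~\ref{poles}, and the complement in $\Pi$ of the singular hyperplanes is connected. By (i), $I$ vanishes on this complement. The same lemma provides a point $(s_1,2s_0,0)$, with $s_1$ close to $s_1^0$, near which $wI$ is holomorphic. This point lies on $\Pi$, so $wI$ vanishes there. It follows from (ii) that $L^S(2s_0,\pi,\wedge^2\otimes\chi)=0$, contrary to Proposition~\ref{shahidi}.

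For Theorem~\ref{main} we take $\chi=1$, unless $n=2m+2$ and $\omega=\ab^{it}$. In that case we take $\chi$ of order $m/2$ if $m\geq4$, and of order $2$ if $m=2$. A given $\sigma$ is supercuspidal at only finitely many places, so varying $v_0$ produces infinitely many $\sigma$. \qed

\section{The Test Vector}\label{sec:vector}
We split the indices $1,\dots,n$ into two chains, each in increasing order:
\begin{align*}
\cA&=\{a_1,\dots,a_m\}=\{3,4,\ 7,8,\ \dots,\ 2m-1,2m\},\\
\cB&=\{b_1,\dots,b_{n-m}\}=\{1,2,\ 5,6,\ \dots,\ 2m-3,2m-2\}\cup\{2m+1,\dots,n\}.
\end{align*}
For $j\neq1,3$, let $j^-$ be the predecessor of $j$ in its chain. Thus $j^-=j-1$ if $j$ is even or $j=2m+3$, and $j^-=j-3$ otherwise. Notice that $j^-\not\equiv j$ and $a_i\equiv i$ modulo $2$.

In the rest of this section, all groups are taken over $F_{v_0}$. Choose a polynomial
$$T^m-\sum_{i=2,4,\dots,m}c_iT^{m-i}\in\oo[T]$$
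that is irreducible modulo $\p$. For example, take a generator of the multiplicative group of the extension of $\oo/\p$ of degree $m/2$, and lift the minimal polynomial of its square root. Define a matrix $\Gamma$ by
$$e_j\Gamma=e_{j^-}\quad(j\neq1,3),\qquad e_1\Gamma=e_4,\qquad e_3\Gamma=\sum_{i=2,4,\dots,m}c_ie_{a_i}.$$
Then $\Gamma$ interchanges the even and the odd coordinates, and $\Gamma_\cA$ is irreducible modulo $\p$. It follows that $e_n$ is a cyclic vector for $\Gamma$ modulo $\p$. So the matrix $g_0$ with rows $e_n\Gamma^{n-1},\dots,e_n\Gamma,e_n$ lies in $(H\cap P)(\oo)$. It fixes $e_{n-1}$ if $\tau=2$.

Let $K^1$ be the group of $k\in P(\oo)$ with $k\equiv1\bmod\p$, and consider its character
$$\theta(k)=\psi\big(\tr(\Gamma(k-1))\big).$$
We call $\varphi$ a \emph{$\theta$-vector} if $\pi(k)\varphi=\theta(k)\varphi$ for all $k\in K^1$.

\begin{lemma}\label{vector}
\textup{(a)} The Whittaker model of $\pi_{v_0}$ contains a $\theta$-vector $W_0$ which equals $1$ on $g_0(K^1\cap H)$, and whose restriction to $R$ is supported on $(N\cap R)g_0(K^1\cap H)$.

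\textup{(b)} If $N'$ is the unipotent radical of any proper parabolic subgroup of $\GL(\cA)$, then $\theta$ is non-trivial on $N'\cap K^1$.
\end{lemma}

\begin{proof}
(a) The matrix $g_0\Gamma g_0^{-1}$ sends $e_i$ to $e_{i-1}$ for $i\geq2$. Hence $\theta(g_0^{-1}ug_0)=\psi(\sum u_{i,i+1})$ for $u\in N\cap K^1$. So there is a well defined function on $P$, supported on $Ng_0K^1$, given by
$$ug_0k\mapsto\psi\Big(\sum u_{i,i+1}\Big)\theta(k).$$
It is the restriction of a Whittaker function, which we average against $\theta^{-1}$ to obtain $W_0$. The character $\theta$ is trivial on $K^1\cap H$, because $\Gamma$ reverses parity.

As for the support, we have $R=(N\cap R)(H\cap P)$. If $h\in H$ lies in $Ng_0K^1$, then $hg_0^{-1}=ub$ uniquely, with $u\in N$ and $b\in K^1$ lower triangular. Conjugation by $\diag((-1)^i)$ shows that $u,b\in H$.

(b) Otherwise the reduction of $\Gamma_\cA$ is orthogonal, for the trace form, to the nilradical of a proper parabolic subalgebra. It then lies in that subalgebra, although it is irreducible.
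\end{proof}

From now on, the form $\varphi$ in $I$ is a pure tensor with Whittaker function $W_0$ at $v_0$. Let $K_0\subset G'(\oo)$ be a principal congruence subgroup, of level divisible by $\p^2$, which fixes $W_0$. At $v_0$ we take each section to be $1$ on $K_0$ and supported on the product of its parabolic subgroup with $K_0$. Then
\begin{equation}\label{eqn:support}
f_{v_0}\text{ is supported on }ZQK_0.
\end{equation}
For $\tau=2$ this holds because every root group lies in one of the two parabolic subgroups. The data at the other places will be chosen in Section~\ref{sec:residue}.

\section{Application of Rankin-Selberg Theory}\label{sec:RS}
Let
$$U=\{u\in N:u_{2i,2i+1}=0\text{ for }1\leq i\leq m\},\qquad\psi_U(u)=\psi\Big(\sum_{j\neq1,3}u_{j^-,j}\Big),$$
and put $\varphi_U(g)=\int_{[U]}\varphi(ug)\psi_U^{-1}(u)\,du$. Let $d(\zeta)$ be the diagonal matrix with entries $\zeta$ on $\cA$ and $1$ on $\cB$. It preserves $\psi_U$.

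\begin{proposition}\label{mellin}
Assume (\ref{eqn:hypothesis}). Then every $\theta$-vector $\varphi\in\pi$ satisfies
$$\int_{F^\times\bs\A^\times}\varphi_U(d(\zeta))\,\chi^{m/2}(\zeta)|\zeta|^{m(s_0-\tau/2)}\,d^\times\zeta=0.$$
\end{proposition}

\begin{proof}
Consider sequences of integers $r=(r_1,\dots,r_m)$ with $1\leq r_i\leq i+1$ and $r_{i+1}-r_i\in\{0,1\}$. Let $U^r\subset P$ be the unipotent group whose free entries are
$$(a_i,a_j)\text{ and }(b_i,b_j)\text{ for }i<j,\qquad(a_i,b_j)\text{ for }j>r_i,\qquad(b_j,a_i)\text{ for }j<r_i.$$
The formula for $\psi_U$ defines a character of $U^r$, which agrees with $\theta$ on $U^r\cap K^1$. Let $\varphi^r$ be the corresponding Fourier coefficient. For $r=(2,3,\dots,m+1)$ we have $U^r=U$.

We start from $r=(1,\dots,1)$. Then $U^r=(N\cap\GL(\cA))\,Y$, where $Y$ is the unipotent radical of type $(m,1,\dots,1)$ for the ordering $(\cA,\cB)$. For $g\in\GL(\cA)(\A)$, put
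$$\Psi(g)=\int_{F^\times\bs\A^\times}\int_{[Y]}\varphi(y\,d(\zeta)g)\psi_U^{-1}(y)\,dy\ \chi^{m/2}(\zeta)|\zeta^m\det g|^{s_0-\frac{n-m}2}\,d^\times\zeta.$$
By the theory of Jacquet, Piatetski-Shapiro and Shalika (see \cite{Cog}), $\Psi$ is rapidly decreasing modulo the center. Moreover, its integral against a cusp form in a representation $\sigma$ with central character $\chi^{m/2}$ is the value at $s_0$ of an entire multiple of $L(s,\pi\times\sigma)$.

The function $\Psi$ transforms by $\theta$ under $K^1\cap\GL(\cA)$. By Lemma~\ref{vector}(b), a function with this property that is left invariant under a non-trivial unipotent radical must vanish. Applied to constant terms, this shows that $\Psi$ is cuspidal. Applied to parabolically induced representations, it shows that $\Psi$ pairs non-trivially only with $\sigma\in\cF$. So $\Psi=0$ by (\ref{eqn:hypothesis}). Its Whittaker coefficient gives
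\begin{equation}\label{eqn:start}
\int_{F^\times\bs\A^\times}\varphi^{(1,\dots,1)}(d(\zeta))\,\chi^{m/2}(\zeta)|\zeta|^{m(s_0-\frac{n-m}2)}\,d^\times\zeta=0.
\end{equation}

We now exchange roots, as in \cite{JS} and \cite[Chapter 7]{GRS}. Let $r'$ be an allowed sequence obtained from $r$ by raising $r_i=l$ to $l+1$. The group $U^{r'}$ arises from $U^r$ on replacing the root group $u_+(x)=1+xE_{a_i,b_{l+1}}$ by $u_-(y)=1+yE_{b_l,a_i}$. The commutator of these elements is $1+xyE_{b_l,b_{l+1}}$. Fourier expansion along $u_+$, followed by integration along $u_-$, therefore yields
$$\varphi^{r'}(d(\zeta))=\int_\A\varphi^r(u_-(y)d(\zeta))\,dy=|\zeta|^{-1}\int_\A\varphi^r(d(\zeta)u_-(y))\,dy.$$
Every $\theta$-vector is fixed by $u_+(\p)$ and $u_-(\p)$. By the Dixmier-Malliavin theorem \cite{DM}, $\varphi$ is a finite sum of vectors $\int_\A\phi(x)\pi(u_+(x))\varphi_1\,dx$. Here $\varphi_1$ is a $\theta$-vector, $\phi\in C_c^\infty(\A)$, and the component of $\phi$ at $v_0$ is the indicator function of $\p$. Such a vector contributes $\hat\phi(y)\varphi_1^r(d(\zeta)u_-(y))$ to the last integrand. Hence
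$$\varphi^{r'}(d(\zeta))=|\zeta|^{-1}\varphi_2^r(d(\zeta)),\qquad\varphi_2=\sum\int_\A\hat\phi(y)\pi(u_-(y))\varphi_1\,dy.$$
At $v_0$, the function $\hat\phi$ is supported on $\p$, so $\varphi_2$ is again a $\theta$-vector.

We pass from $(1,\dots,1)$ to $(2,\dots,m+1)$ in $m(m+1)/2$ such steps: we raise $r_m,\dots,r_1$, then $r_m,\dots,r_2$, and so on. Each step increases the exponent in (\ref{eqn:start}) by one, and the final exponent is $m(s_0-\tau/2)$.
\end{proof}

\section{Unfolding of the Integral}\label{sec:unfold}
In this section we prove Proposition~\ref{main-proposition}(i). We fix a point of $\Pi$ with $(s_1,s_2)$ large. Then, with absolute convergence,
\begin{equation}\label{eqn:unfolded}
I=\int_{Z(\A)Q(F)\bs G'(\A)}\varphi(g)f(g)\,dg.
\end{equation}
This is clear for $\tau\leq1$. For $\tau=2$, the function $E$ is a sum over rational triples $(V_0'\subset V_1',V_2')$. By (\ref{eqn:support}), only those with $V_1'+V_2'=F^n$ and $V_0'\cap V_2'=0$ contribute, and they form a single orbit with stabilizer $ZQ$.

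We integrate first along the cosets $Q(\A)g$, where we may take $g_{v_0}\in K_0$. It then suffices to show that
\begin{equation}\label{eqn:period}
\int_{[Q]}\varphi(q)\Xi(q)\,dq=0
\end{equation}
for every $\theta$-vector $\varphi$ for which this integral converges absolutely.

\subsection{Expansion Along the Columns}
For $2\leq j\leq n$, let $C_j\subset U$ be the subgroup supported on the $j$-th column, and let $U_j=C_j\cdots C_n$. Let $\varphi_j$ be the Fourier coefficient of $\varphi$ along $(U_j,\psi_U)$. Thus $\varphi_2=\varphi_U$, and we put $\varphi_{n+1}=\varphi$. The subgroup $C_j\cap Q$ of $C_j$ is defined by the vanishing of the entries in the rows
$$J_j=\{i\leq j^-:i\equiv j^-\bmod2\},\qquad\text{except that } J_3=\emptyset,\quad J_{2m+3}=\cV.$$
For $\xi\in F^{J_j}$, let $\psi_\xi$ be the character of $U_j$ which equals $\psi_U$ on $U_{j+1}$ and $\psi(\sum_i\xi_iu_{ij})$ on $C_j$. Let $\varphi_{j,\xi}$ be the corresponding coefficient. Fourier expansion on $[C_j]$ gives
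\begin{equation}\label{eqn:fourier}
\int_{[U_j\cap Q]}\varphi_{j+1}(uq)\,du=\sum_{\xi\in F^{J_j}}\varphi_{j,\xi}(q).
\end{equation}

Let $Q_j$ consist of the $q\in Q$ such that, for every $i\geq j$ with $i\neq3$, the row $i^-$ of $q$ vanishes to the left of the diagonal and $q_{i^-i^-}=q_{ii}$. Then
$$Q_{n+1}=Q,\qquad Q_2=(U\cap Q)\,d(\GL_1).$$
The group $Q_{j+1}$ contains $\GL(J_j)$ and $U_j\cap Q$. In each of its elements the rows $j,\dots,n$ vanish to the left of the diagonal, as does the row $j-1$ when $j\leq2m+1$ is odd. Hence $Q_{j+1}$ normalizes $U_j$, and
\begin{equation}\label{eqn:action}
\psi_\xi(quq^{-1})=\psi_{\xi'}(u),\qquad\xi'=q_{jj}^{-1}\,\xi\,q_{J_j}\qquad(q\in Q_{j+1}).
\end{equation}
For $j\neq3$, the non-zero $\xi$ therefore form one orbit, and $Q_j$ is the stabilizer of $\xi=e_{j^-}$. The remaining term is removed by the test vector.

\begin{lemma}\label{degenerate}
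Let $\varphi$ be a $\theta$-vector and $q\in Q(\A)$. Then $\varphi_{j,0}(q)=0$ for $j\neq3$. Moreover, $\varphi_U(q)=0$ unless $q_{v_0}\in Q_2(F_{v_0})(K^1\cap Q)$.
\end{lemma}

\begin{proof}
We work at $v_0$. Say that $q$ is compatible with a character $\psi'$ of $U_j$ if $\psi'(qkq^{-1})=\theta(k)$ for all $k\in K^1\cap q^{-1}U_jq$. This is necessary for the $\psi'$-coefficient of $\varphi$ to be non-zero at $q$, and it depends only on $qK^1$. We show by descending induction on $j$ that compatibility with $(U_j,\psi_U)$ implies $q\in Q_j(K^1\cap Q)$. There is nothing to prove at the steps $j=n+1$ and $j=3$.

Let $q$ be compatible with $(U_j,\psi_\xi)$. It is then compatible with $(U_{j+1},\psi_U)$, so we may assume that $q\in Q_{j+1}$. Since $\theta=\psi_U$ on $U\cap K^1$, the vector $\xi'$ in (\ref{eqn:action}) is congruent to $e_{j^-}$ modulo $\p$. In particular $\xi\neq0$, which proves the first assertion. If $\xi=e_{j^-}$, we choose $k\in K^1\cap\GL(J_j)$ with $e_{j^-}k=\xi'$. Then $qk^{-1}\in Q_j$, which completes the induction.
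\end{proof}

Let $\kappa$ be a continuous compactly supported function of the three positive numbers $|\det q_\cK|$, $|\det q_\cV|$ and $|\det q_\cO|$. By (\ref{eqn:fourier}) and Lemma~\ref{degenerate}, the integral
\begin{equation}\label{eqn:stage}
\int_{Q_j(F)\bs Q(\A)}\varphi_j(q)\,\Xi(q)\kappa(q)\,dq\qquad(2\leq j\leq n+1)
\end{equation}
is independent of $j$, provided that it converges absolutely for every $j$.

\subsection{Convergence}\label{sec:convergence}
For $j=n+1$, the integrand of (\ref{eqn:stage}) is bounded and its support has finite volume. For $j\leq n$ we use Iwasawa coordinates $q=uhtk$. Here $u$ is unipotent, $h$ lies in the blocks of $Q_j$ that are not yet triangular, $t$ is diagonal in the other coordinates, and $k\in K$. Put $y_i=t_{i^-}/t_i$. By Section~\ref{sec:cusp},
$$\varphi_j(q)\ll\prod_{i\geq j,\ i\neq3}\Phi(y_i).$$
On the support of $\kappa$, and for fixed $t$, the variables $u$ and $h$ run over sets of bounded volume modulo rational points. As the three determinants are of size one, the density of the measure is bounded by $\prod|t_{i^-}|^{c_i}$, with all $c_i\geq2$, times a power of $|t_{2m}|$. Each $t_{i^-}$ is a product of $y$'s which includes $y_i$, multiplied by $t_{2m}$ if $i\in\cA$. So each $y_i\in\A^\times$ is integrated against $\Phi(y_i)|y_i|^{c}$ with $c\geq2$.

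If $\tau\leq1$, the remaining variable $t_{2m}$ lies in a compact subset of $F^\times\bs\A^\times$. If $\tau=2$, the same is true of $t_{2m}y_n$. In this case (\ref{eqn:decay}) with $J=\{1,\dots,n-2\}$ provides a factor $|y_n|^A$, which absorbs any power of $|t_{2m}|$. Thus (\ref{eqn:stage}) converges absolutely.

For $j=2$, it converges absolutely even without $\kappa$. Indeed, write $t=d(\zeta)t'$ with $t'_{2m}=1$, and use the coordinates $\zeta$ and $y_i$. Counting roots, we find that the modulus of $d(\zeta)$ on $U\cap Q$ is $\delta(\zeta)=|\zeta|^{-m/2}$, $1$ or $|\zeta|^{m-1}$, according as $\tau=0$, $1$ or $2$. Since $\Xi\circ d=\alpha^{m/2-1}\beta^{m/2}\gamma$, we get
\begin{equation}\label{eqn:exponent}
\Xi(d(\zeta))\delta(\zeta)^{-1}=\chi^{m/2}(\zeta)|\zeta|^{\frac m2(s_2-\tau)-w}=\chi^{m/2}(\zeta)|\zeta|^{m(s_0-\tau/2)}
\end{equation}
on $\Pi$. We apply (\ref{eqn:decay}) with $J=\{1\}$ and with $J=\{1,3\}$. This gives the factors $|\zeta|^{Am/n}$ and $|\zeta|^{-A(n-2m)/n}$, at the cost of powers of the $|y_i|$. As $n>2m$, the integral over $\zeta$ converges for an $A$ that does not depend on $(s_1,s_2)$.

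Up to a bounded quantity, the exponent of $|y_i|$ is the sum of the real exponents of $\Xi$ at the indices that precede $i$ in its chain. This is a non-empty sum of terms $\Re(s_1)$ and $\Re(s_2-s_1)$, except for $i=2m+3$, where it is
$$\Re\big((\tfrac m2+1)s_2-w\big)=\Re(s_2)+O(1).$$
All these exponents are large, so the integrals over the $y_i$ converge.

\subsection{Vanishing on the Plane $\Pi$}
Letting $\kappa$ increase to $1$, we see that the left side of (\ref{eqn:period}) equals
$$\int_{Q_2(F)\bs Q(\A)}\varphi_U(q)\Xi(q)\,dq.$$
We integrate first along the cosets $Q_2(\A)q$. By Lemma~\ref{degenerate} we may take $q_{v_0}\in K^1$, so that $\pi(q)\varphi$ is a $\theta$-vector. By (\ref{eqn:exponent}), the inner integral is that of Proposition~\ref{mellin} for this vector. It vanishes, and Proposition~\ref{main-proposition}(i) follows.

\section{Computation of the Residue}\label{sec:residue}
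It remains to prove Proposition~\ref{main-proposition}(ii). We take factorizable data, spherical and normalized outside $S$, and write $W=\prod_vW_v$ for the Whittaker function of $\varphi$.

\subsection{Euler Product}
Put $\cE(g)=\sum_{\delta\in Q(F)\bs R(F)}f(\delta g)$. By (\ref{eqn:unfolded}), which holds wherever $E$ converges absolutely, we have
\begin{equation}\label{eqn:partial}
I=\int_{Z(\A)R(F)\bs G'(\A)}\varphi(g)\cE(g)\,dg.
\end{equation}
If $\tau\leq1$, then $\cE$ is an Eisenstein series on $G_0=\GL(\{2,4,\dots,2m\})$. If $\tau=2$, it is $f_2$ times an Eisenstein series on $\GL(V_1)$. In both cases the parameter of this series is $w$. The other summations in $E$ are attached to maximal parabolic subgroups. By (\ref{eqn:forms}), they converge absolutely for large $(s_1,s_2)$ when $w$ lies in a given compact set free of poles. So (\ref{eqn:partial}) remains valid on a small circle around $w=0$, and we may take Laurent coefficients under the integral sign.

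For $\tau\leq1$, put $\cE^\psi=\cE$ and $f^\psi=f$. For $\tau=2$, put
\begin{align*}
\cE^\psi(g)&=\int_{[C_n]}\cE(ug)\psi(u_{n-1,n})\,du,\\
f^\psi(g)&=\int_{\A^2}f\big((1+aE_{2m,n}+bE_{n-1,n})g\big)\psi(b)\,da\,db.
\end{align*}
In the latter case $\cE$ is a sum over the planes in $V_1$ that do not contain $e_n$. Only those whose image modulo $e_n$ contains $e_{n-1}$ contribute to $\cE^\psi$, and these images correspond to lines in $F^m$. In all cases, therefore, $\cE^\psi$ is the Eisenstein series of type $(m-1,1)$ on $G_0$ formed from $f^\psi$. This section transforms by the character $\alpha(\det p)|p_{2m,2m}|^{-m-w}$.

It is holomorphic near $w=0$. Indeed, for $\tau=2$ the local integrals converge when $\Re(m+1+w)>2$. At $v\notin S$, with residue field of order $q$, we integrate $\max(1,|a|,|b|)^{-m-1-w}$ and obtain, for diagonal $t\in P(F_v)$,
\begin{equation}\label{eqn:divisor}
f_v^\psi(t)=(1-q^{-m-1-w})\,\Xi(t)\,|t_{2m}t_{n-1}|\sum_{i=0}^{\val(t_{n-1})}q^{i(1-m-w)}.
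\end{equation}
So $\cE^\psi$ has at most a simple pole at $w=0$. Its residue is a non-zero constant times
$$f^\natural(g)=\int_{K\cap G_0(\A)}f^\psi(kg)\big|_{w=0}\ \alpha^{-1}(\det k)\,dk.$$
The function $f^\natural$ transforms on the left by $\alpha\ab^{-1}$ under $G_0$ and by $\beta$ under $\GL(\cO)$. It is left invariant under $N\cap H$.

We can now unfold as in \cite{BF}, expanding $\varphi$ along the columns of $N$ from right to left. For $\tau=2$ the first step is Parseval's identity on $[C_n]$. Its zero term vanishes by cuspidality, and its other terms are translates of the one containing $\cE^\psi$. At every other step, the entries of the $j$-th column in the rows $i\equiv j\bmod 2$ are integrated trivially. Among the modes in the other rows, the zero mode vanishes by cuspidality and the rest form one orbit. Convergence is checked as in Section~\ref{sec:convergence}, with $y_i=t_{i-1}/t_i$ and with a cutoff in the even and odd determinants.

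It follows that the pole of $I$ along $w=0$ is at most simple for large $(s_1,s_2)$, and hence everywhere. Moreover, for large $(s_1,s_2)$,
\begin{equation}\label{eqn:euler}
\Res_{w=0}I=c\prod_vI_v,\qquad I_v=\int_{Z(N\cap R)(F_v)\bs G'(F_v)}W_v(g)f_v^\natural(g)\,dg,
\end{equation}
with a constant $c\neq0$. In $I_v$ we integrate first along $R$; that is, we first form
$$\Lambda_v(g)=\int_{(N\cap R)(F_v)\bs R(F_v)}W_v(hg)f_v^\natural(hg)\,dh.$$

\subsection{Places in $S$}\label{sec:ramified}
By (\ref{eqn:support}) and Lemma~\ref{vector}(a), $I_{v_0}$ is a positive multiple of the integral of $f_{v_0}^\natural$ over $K^1\cap H$. The function $f_{v_0}^\psi$ is non-negative on $(H\cap P)(\oo)$ and positive at $1$. For $\tau=2$, this is because (\ref{eqn:support}) confines $a$ and $b$ to $\p^2$, where $\psi$ is trivial. Hence $I_{v_0}$ is a positive constant.

Let $v\in S$ with $v\neq v_0$. We estimate $\Lambda_v(g)$ in Iwasawa coordinates by (\ref{eqn:whittaker}). For even $i$, the exponent of $|t_i/t_{i+1}|$ in the integrand is
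$$\frac i2\Re(s_2)-\vartheta\min(i,n-i),$$
diminished by $m-1$ if $\tau=2$ and $i=n-1$. For odd $i$, it is $\Re(s_1+\frac{i-1}2s_2)+O(1)$. All these are positive on a domain
$$\mathcal D=\{\Re(s_1)>C,\ \Re(s_2)>1-\epsilon\}.$$
So $\Lambda_v(g)$ is holomorphic on $\mathcal D$ and continuous in $g$.

Fix a point $(s_1^0,2s_0)\in\mathcal D$. Taking sections of small support, we arrange that $f_v^\natural(1)\neq0$ at this point. Taking $W_v|_P$ of small support modulo $N$, we then arrange that $\Lambda_v(1)\neq0$. Finally, we multiply $f_v$ by a non-negative bump function at the base point of $ZR\bs G'$. For $\tau=2$ we use a product of bump functions on the two Grassmannians, so that $f$ remains a product of standard sections. Then $I_v$ is an average of $\Lambda_v(g)$ over $g$ close to $1$. It is holomorphic on $\mathcal D$ and non-zero at $(s_1^0,2s_0)$.

\subsection{Unramified Places}
Let $v\notin S$, with uniformizer $\varpi$. Let $x_1,\dots,x_n$ be the Satake parameters of $\pi_v$, and put $D=x_1\cdots x_n$. Define $X$ and $Y$ by
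$$X=q^{-s_1-\tau/2+\iota},\qquad XY=\chi(\varpi)q^{-s_2}.$$
With $s_\lambda$ denoting the Schur functions, we set
$$A_\lambda=s_\lambda(x)X^{\lambda_1+\lambda_3+\cdots}Y^{\lambda_2+\lambda_4+\cdots},\qquad\cG(u)=\sum_{\lambda_1\geq\cdots\geq\lambda_n\geq0}A_\lambda u^{\lambda_{n-1}}.$$
Littlewood's identity \cite[I.5]{Mac} states that
$$\cG(1)=\prod_i(1-Xx_i)^{-1}\prod_{i<j}(1-XYx_ix_j)^{-1}.$$
If $\tau\leq1$, Shintani's formula $W_v(\varpi^\lambda)=\delta_N^{1/2}(\varpi^\lambda)s_\lambda(x)$ gives
\begin{equation}\label{eqn:unramified1}
I_v=\sum_{\lambda_n=0}A_\lambda=\big(1-DX^{\lceil n/2\rceil}Y^{\lfloor n/2\rfloor}\big)\cG(1).
\end{equation}

For $\tau=2$ we need a further identity. The three $L$-factors of $\pi$ that result are of the same type as those found by Ma \cite{Ma}, by a different computation.

\begin{lemma}\label{schur}
Let $n=2k+1$, $y=uD(XY)^{k+1}$, $y'=uD(XY)^k$ and $T=uD^2(XY)^n$. Then
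$$(1-T)\cG(1)-u(1-uT)\cG(u)=(1-u)\cG(1)\prod_{i=1}^n\frac{1-yx_i}{1-y'/x_i}.$$
\end{lemma}

\begin{proof}
Each $\lambda$ is obtained by adding a horizontal strip to a unique partition with even columns, namely $(\lambda_2,\lambda_2,\dots,\lambda_{2k},\lambda_{2k},0)$. The part $\lambda_{n-1}$ is unchanged. By Pieri's rule, $\cG(u)/\cG(1)$ is therefore not affected if we restrict both sums to partitions with even columns. After rescaling the $x_i$, we may assume that $XY=1$, so that $y=y'=uD$ and $T=yD$. We may also assume that the $x_i$ are small and distinct.

For $\lambda_n=0$, the Weyl character formula gives
$$s_\lambda(x)=\sum_is_\lambda\big((x_j)_{j\neq i}\big)\prod_{j\neq i}(1-x_i/x_j)^{-1}.$$
We sum over $\lambda$ with even columns, using Littlewood's identity in $2k$ variables, and get
\begin{equation}\label{eqn:partial-fractions}
\frac{\cG(u)}{\cG(1)}=\sum_i\frac{1-D/x_i}{1-y/x_i}\prod_{j\neq i}\frac{1-x_ix_j}{1-x_i/x_j}.
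\end{equation}
The lemma asserts that this equals
$$\frac{D}{y(1-y^2)}\left(1-yD-\Big(1-\frac yD\Big)\prod_i\frac{1-yx_i}{1-y/x_i}\right).$$
As $n$ is odd, the product equals $\mp D$ at $y=\pm1$. So the bracket vanishes at $y=0$ and $y=\pm1$. Both expressions are thus rational functions of $y$ that vanish at infinity and have poles only at the $x_i$. Their polar parts there agree, so they are equal.
\end{proof}

Now let $\tau=2$, $k=m+1$ and $u=q^{m-1}$, and write $[l]=1+u+\cdots+u^l$. We have
$$f_v^\natural(g)=(1-q^{-k})\,\eta(\det g)\cW(g)f_{2,v}(g),$$
where $\cW$ is spherical. On the stabilizer of $V_1$, it factors through a Hecke eigenfunction on $\GL(V_1)=\GL_{k+1}$. By (\ref{eqn:divisor}), and since this eigenfunction has central character $\mu^{k+1}\nu^{-2}$,
$$\cW\big(\diag(t_2,t_4,\dots,t_{2k},p)\big)=[\val(t_{2k}/p)]\,\mu(p)|p|^{-k}\prod_{i\text{ even}}\mu(t_i)|t_i|^{-1}.$$
Let $\xi_1$ and $\xi_2$ be the matrices whose rows are the standard bases of $V_1$ and $V_2$, and let $\mathbf 1$ denote the indicator function of integral matrices. By the unramified computation of Godement and Jacquet \cite{GJ},
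\begin{align*}
\int_{\GL_{k+1}(F_v)}\mathbf 1(h_1^{-1}\xi_1g)\,\cW(h_1)\,dh_1&=Z_1\cW(g),\\
\int_{\GL_{k+1}(F_v)}\mathbf 1(h_2^{-1}\xi_2g)\,\rho(\det h_2)\,dh_2&=Z_2f_{2,v}(g).
\end{align*}
Here $Z_1$ and $Z_2$ are products of local $L$-factors of $\mu^{-1}$ and $\rho^{-1}$ respectively, at integers that do not depend on $v$.

We insert these formulas into $I_v$. For large $(s_1,s_2)$, the Iwasawa decomposition shows that the resulting triple integral converges absolutely. The group $N\cap R$ acts on $V_1$ and $V_2$ as the product of their upper unipotent groups. So we may transfer the quotient by $Z(N\cap R)$ from $g$ to $(h_1,h_2)$, and take
$$h_1=\diag(t_2,t_4,\dots,t_{2k},\varpi^{-i}),\qquad h_2=\diag(t_1,t_3,\dots,t_{2k-1},\varpi^{-j}),$$
with $\min(i,j)=0$. The condition on $g$ is then that $t^{-1}g$ be integral, where $t=\diag(t_1,\dots,t_{2k},1)$. By \cite{GJ} again, the integral of $W_v(g)\eta(\det g)$ over such $g$ is
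$$W_v(t)\eta(\det t)\prod_l(1-yx_l)^{-1},\qquad y=q^k\eta(\varpi)=uD(XY)^{k+1}.$$
Put $T_1=\mu^{-1}(\varpi)=DX^{k+1}Y^k$ and $T_2=q^k\rho^{-1}(\varpi)=y/X$, so that $T_1T_2=T$. Shintani's formula now gives
\begin{align*}
\frac{Z_1Z_2}{1-q^{-k}}\,I_v\prod_l(1-yx_l)&=\sum_{\lambda_n=0}A_\lambda\sum_{\min(i,j)=0}T_1^iT_2^j\,[\lambda_{n-1}+i]\\
&=\frac{(1-T)\cG(1)-u(1-uT)\cG(u)}{(1-u)(1-T_2)}.
\end{align*}
In the last step we used $\sum_{\lambda_n=0}A_\lambda u^{\lambda_{n-1}}=(1-uT_1)\cG(u)$. By Lemma~\ref{schur},
\begin{equation}\label{eqn:unramified2}
I_v=\frac{1-q^{-k}}{Z_1Z_2(1-T_2)}\ \cG(1)\ L\big(ks_2-m+1,\tilde\pi_v\otimes\omega_v\chi_v^{k}\big).
\end{equation}

\subsection{The Factor $M(s_1,s_2)$}
We combine (\ref{eqn:euler}), (\ref{eqn:unramified1}) and (\ref{eqn:unramified2}), and continue meromorphically to $\mathcal D$. This gives the formula of Proposition~\ref{main-proposition}(ii), with
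$$M(s_1,s_2)=c\,L^S(s_1+\tau/2-\iota,\pi)\,M_\tau(s_1,s_2)\prod_{v\in S}I_v.$$
Here
$$M_0=L^S(s_1+ms_2,\omega\chi^m)^{-1},\qquad M_1=L^S((m+1)s_2,\omega\chi^{m+1})^{-1},$$
while $M_2$ is the product of
$$\zeta_F^S(m+1)^{-1}L^S\big((m+1)s_2-m+1,\tilde\pi\otimes\omega\chi^{m+1}\big)$$
and a ratio of partial Hecke $L$-functions of $\mu^{-1}$ and $\rho^{-1}$.

At $(s_1^0,2s_0)$, all the displayed Euler products converge absolutely, and the factors $I_v$ are non-zero by Section~\ref{sec:ramified}. The characters $\mu$ and $\rho$ depend non-trivially on $s_1$, so their $L$-functions are finite and non-zero after a small change of $s_1^0$. Therefore $M$ is holomorphic and non-zero near $(s_1^0,2s_0)$, and the proof of Proposition~\ref{main-proposition} is complete.

\begin{thebibliography}{99}

\bibitem{BL} J. Bernstein and E. Lapid, \emph{On the meromorphic continuation of Eisenstein series}, J. Amer. Math. Soc. \textbf{37} (2024).

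\bibitem{BLM} V. Blomer, X. Li and S. D. Miller, \emph{A spectral reciprocity formula and non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$}, J. Number Theory \textbf{205} (2019).

\bibitem{BF} D. Bump and S. Friedberg, \emph{The exterior square automorphic $L$-functions on $\GL(n)$}, Festschrift in honor of I. I. Piatetski-Shapiro, Part II, Israel Math. Conf. Proc. 3, 1990.

\bibitem{Cog} J. W. Cogdell, \emph{Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$}, Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

\bibitem{DM} J. Dixmier and P. Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. \textbf{102} (1978).

\bibitem{GK} I. M. Gelfand and D. A. Kazhdan, \emph{Representations of the group $\GL(n,K)$ where $K$ is a local field}, Lie groups and their representations, Halsted, 1975.

\bibitem{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

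\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

\bibitem{HNS} Y. Hu, P. D. Nelson and A. Saha, \emph{Some analytic aspects of automorphic forms on $\GL(2)$ of minimal type}, Comment. Math. Helv. \textbf{94} (2019).

\bibitem{Jac} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. \textbf{178} (2010).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, Automorphic forms, Shimura varieties, and $L$-functions, Vol. II, Academic Press, 1990.

\bibitem{JN} S. Jana and R. Nunes, \emph{Spectral reciprocity for $\GL(n)$ and simultaneous non-vanishing of central $L$-values}, arXiv:2111.02297.

\bibitem{Kem} A. Kemarsky, \emph{A note on Kirillov model for representations of $\GL_n(\C)$}, arXiv:1412.0406.

\bibitem{Lap} E. Lapid, \emph{A remark on Eisenstein series}, Eisenstein series and applications, Progr. Math. 258, Birkh\"auser, 2008.

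\bibitem{Li} X. Li, \emph{The central value of the Rankin-Selberg $L$-functions}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem{Luo} W. Luo, \emph{Nonvanishing of $L$-functions for $\GL(n,\A_\Q)$}, Duke Math. J. \textbf{128} (2005).

\bibitem{Ma} N. Ma, \emph{Multivariable Rankin-Selberg integrals on $\GL_{2m+1}$}, arXiv:2612.10482.

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

\bibitem{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021).

\bibitem{RY} M. Radziwi\l\l\ and L. Yang, \emph{Non-vanishing of twists of $\GL_4(\A_\Q)$ $L$-functions}, arXiv:2304.09171.

\bibitem{Roh} D. E. Rohrlich, \emph{Nonvanishing of $L$-functions for $\GL(2)$}, Invent. Math. \textbf{97} (1989).

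\bibitem{Sha} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. \textbf{181} (1997).

\bibitem{Wal} N. R. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem{Yang} L. Yang, \emph{Relative trace formula and $L$-functions for $\GL(n+1)\times\GL(n)$}, arXiv:2303.02225.

\bibitem{Yon} K. Yonekura, \emph{Instanton operators and symmetry enhancement in 5d supersymmetric quiver gauge theories}, J. High Energy Phys. (2015), no. 7, 167.

\end{thebibliography}

\end{document}
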